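\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\BSigma}{\mathbf{\Sigma}}
\newcommand{\BPi}{\mathbf{\Pi}}

\begin{document}

\title[No complete obstruction to abelian classification]{There is no complete obstruction to classification by abelian group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among Borel orbit equivalence relations, Hjorth's turbulence accounts for every failure of classification by countable structures. We show that no such theorem exists for classification by actions of abelian Polish groups, the class that contains the (co)homological invariants. We construct a family of actions of a single Polish group, which has an abelian subgroup of index two, for which abelian classifiability is equivalent to Borel reducibility to $c_0$ and is $\BSigma^1_2$-complete.

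As consequences, Borel reducibility to $c_0$ is $\BSigma^1_2$-complete, and the relations that abelian groups fail to classify have no countable basis. One of our actions is not classifiable by abelian groups even though it reduces to $c_0$ on every orbit closure, generically for every topology, and almost everywhere for every measure. The proof shows that abelian invariants for a Banach coset relation ``up to sign'' produce unconditional basic sequences, definably in parameters.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian and (co)homological invariants}
Many classification theorems attach a cohomology class to each object. Complex line bundles have their Chern class, continuous-trace $C^*$-algebras have their Dixmier--Douady class, and group extensions have their class in $\mathrm{Ext}$. When the cochains form Polish groups, two cocycles are cohomologous exactly when they lie in one orbit of a continuous action of an abelian Polish group. So to rule out all such invariants for a given problem, it is enough to rule out classification by abelian group actions.

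This is the strategy of Allison and Panagiotopoulos \cite{AP}. They introduced a dynamical condition, \emph{generic unbalancedness}, which prevents classification by actions of groups with a two-sided invariant metric (TSI groups), and hence by abelian ones. In the other direction, abelian groups classify more than was expected. Allison \cite{Allison} showed that they classify every treeable countable Borel equivalence relation. Frisch and Shinko announced the same for all countable Borel equivalence relations (see \cite{Wang}), and Wang \cite{Wang} proved that the coset relation of $c_0$ already suffices.

One would therefore like to know exactly which problems have abelian invariants, and to have a dynamical reason whenever such invariants do not exist. We show that in general there is no such reason, and that the first question is as complex as the existence of a Borel reduction can be.

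\subsection{Classification problems and complete obstructions}
Let $E$ and $F$ be equivalence relations on standard Borel spaces. We write $E\leq_B F$ if there is a {\bf Borel reduction} from $E$ to $F$, that is, a Borel map $f$ with $xEx'\iff f(x)Ff(x')$. A {\bf Polish $H$-space} is a Polish space $Y$ with a continuous action of the Polish group $H$, and $E^H_Y$ is its orbit equivalence relation. For a class $\mathcal{C}$ of Polish groups, $E$ is {\bf classifiable by $\mathcal{C}$-group actions} if $E\leq_B E^H_Y$ for some $H\in\mathcal{C}$ and some Polish $H$-space $Y$.

The problem that organizes \cite{LP} and \cite{AP} is to find, for a given $\mathcal{C}$, dynamical conditions which exclude this. Its strongest form is the following.

\begin{problem}\label{Problem}
Given $\mathcal{C}$, is there a dynamical obstruction to classification by $\mathcal{C}$-group actions that is {\bf complete}? That is, whenever a Borel orbit equivalence relation is not so classifiable, an action exhibiting the obstruction should reduce to it.
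\end{problem}

The answer is positive for the three classical classes. For compact groups it is given by the Glimm--Effros dichotomy \cite{HKL}. For locally compact groups the complete obstruction is storminess \cite{Hjorth2005}. For non-Archimedean groups it is turbulence: Hjorth \cite{Hjorth2002} proved that a Borel $E^G_X$ is classifiable by countable structures unless a turbulent Polish $G$-space embeds continuously and equivariantly in $X$. We give a negative answer for abelian groups.

\subsection{Definitions and main results}
Let $E_{c_0}$ be the relation on $\R^\N$ given by $x-x'\in c_0$. It is induced by an action of the abelian group $c_0$. Let $\Delta$ be the countable discrete group of eventually constant sequences $s\in\{\pm1\}^\N$, and write $s_\infty$ for the eventual value of $s$. Letting $s$ act on $\ell_1$ as the scalar $s_\infty$, we form
\[G:=\Delta\ltimes\ell_1 \qquad\text{and}\qquad X:=\{\pm1\}^\N\times\R^\N .\]
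The Polish group $G$ is TSI, and it has an open abelian subgroup of index two. For a tree $S$ on $\N\times\N$, let $[S]\subseteq\N^\N\times\N^\N$ be its set of branches. Our main result is the following.

\begin{theorem}\label{T:main}
To every tree $S$ on $\N\times\N$ one can assign a continuous action of $G$ on $\N^\N\times X$, whose orbit closures are the sets $\{p\}\times X$ and whose orbit equivalence relation $E_S$ is Borel uniformly in $S$, so that for every Borel $B\subseteq\N^\N$ the following are equivalent:
\begin{enumerate}
\item the restriction of $E_S$ to $B\times X$ is classifiable by abelian group actions;
\item the restriction of $E_S$ to $B\times X$ is Borel reducible to $E_{c_0}$;
\item there is a Borel map $u\colon B\to\N^\N$ with $(p,u(p))\in[S]$ for all $p\in B$.
\end{enumerate}
\end{theorem}

Here ``uniformly'' means that $\{(S,a,b)\mid aE_Sb\}$ is a Borel set. In the first corollary, Borel equivalence relations are identified with their Borel codes.

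\begin{corollary}[Complexity]\label{C:complexity}
The set of trees $S$ for which $E_S$ is classifiable by abelian group actions is $\BSigma^1_2$-complete. Consequently:
\begin{enumerate}
\item the set of Borel equivalence relations $E$ with $E\leq_B E_{c_0}$ is $\BSigma^1_2$-complete;
\item every class of Borel equivalence relations which contains those reducible to $E_{c_0}$, and whose members are all classifiable by abelian group actions, is $\BSigma^1_2$-hard;
\item there is no countable, or even $\BSigma^1_2$, family $\mathcal{B}$ of Borel equivalence relations so that a Borel orbit equivalence relation fails to be classifiable by abelian group actions exactly when some member of $\mathcal{B}$ Borel reduces to it.
\end{enumerate}
\end{corollary}

Part (2) applies to classification by cohomology with Polish coefficients; see Proposition \ref{P:cohomology}.

\begin{corollary}[No complete obstruction]\label{C:invisible}
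There is a Polish $G$-space $W$ such that $E^G_W$ is Borel and not classifiable by abelian group actions, and yet:
\begin{enumerate}
\item the restriction of $E^G_W$ to each orbit closure is Borel reducible to $E_{c_0}$;
\item for every Polish space $Y$ and every Baire-measurable $g\colon Y\to W$, there is an invariant Borel set $W'$ on which $E^G_W$ is Borel reducible to $E_{c_0}$, with $g^{-1}(W')$ comeager;
\item for every Borel probability measure on $W$, there is a conull invariant Borel set on which $E^G_W$ is Borel reducible to $E_{c_0}$.
\end{enumerate}
\end{corollary}

Turbulence, storminess and unbalancedness each exclude classification on every comeager set. By (2), no action that excludes abelian classification in this way reduces to $E^G_W$, whatever the acting group. By (3), the same holds for obstructions that come from ergodic theory. This is our answer to Problem \ref{Problem}.

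The negative half of Theorem \ref{T:main} comes from a general theorem about Banach spaces. Let $c_{00}$ be the space of finitely supported real sequences. For $I\subseteq\N$, let $w|_I$ be the sequence which agrees with $w$ on $I$ and vanishes elsewhere. We call a norm on $c_{00}$ {\bf bimonotone} if
\[\|w\|_\infty\leq\|w\|\leq\|w\|_1 \qquad\text{and}\qquad \|w|_I\|\leq\|w\| \text{ for every interval } I.\]
Its completion is the Banach space $V=\{x\in\R^\N\mid \lim_{m,n\to\infty}\|x|_{[m,n)}\|=0\}$. A set $M\subseteq\N$ is {\bf unconditional} for this norm if there is $C$ with $\|\theta w\|\leq C\|w\|$ for all $w\in c_{00}$ supported on $M$ and all $\theta\in\{\pm1\}^\N$. The product $\theta w$ is taken coordinatewise.

\begin{definition}
The {\bf sign relation} of $V$ is the equivalence relation $E^\pm_V$ on $X$ in which $(\sigma,x)$ and $(\sigma',x')$ are equivalent if, for some $\varepsilon\in\{\pm1\}$,
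\[\sigma'_n=\varepsilon\sigma_n\text{ for all but finitely many } n, \qquad\text{and}\qquad x'-\varepsilon x\in V.\]
\end{definition}

A family $(\|\cdot\|_p)_{p\in P}$ of norms over a standard Borel space $P$ is {\bf Borel} if $p\mapsto\|w\|_p$ is Borel for each $w\in c_{00}$. We write $\bigsqcup_p E^\pm_{V_p}$ for the disjoint union of the sign relations, on $P\times X$.

Fix once and for all a map $\pi\colon\N\setminus\{0\}\to\N$ with $\pi(n)<n$, such that every $n\in\N$ has infinitely many preimages. A {\bf chain} is a nonempty finite or infinite set $\{n_0<n_1<\cdots\}$ with $\pi(n_{i+1})=n_i$ for all $i$.

\begin{theorem}\label{T:obstruction}
Let $(\|\cdot\|_p)_{p\in P}$ be a Borel family of bimonotone norms. If $\bigsqcup_pE^\pm_{V_p}$ is classifiable by abelian group actions, then there is a Borel map which assigns to each $p\in P$ an infinite chain that is unconditional for $\|\cdot\|_p$.
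\end{theorem}

Several ingredients come from earlier work. Adams and Kechris \cite{AK} used Borel uniformization to prove that Borel reducibility between countable Borel equivalence relations is $\BSigma^1_2$-complete. Todor\v{c}evi\'c and Vidny\'anszky \cite{TV} used a complexity theorem to refute the existence of a basis, in the setting of Borel chromatic numbers. For the fixed target $E_0$, Frisch, Shinko and Vidny\'anszky \cite{FSV} obtained $\BSigma^1_2$-completeness assuming a negative answer to the union problem.

Our norms are of Tsirelson type. Kurka \cite{Kurka} exploited the fact that such a space becomes a $c_0$-sum of finite dimensional spaces when its defining compact family has an infinite member, and Farah \cite{Farah} brought Tsirelson norms into the theory of Borel reducibility. Summing along chains, in order to destroy unconditionality, goes back to James \cite{James} and to Maurey and Rosenthal \cite{MR}. The conclusion of Theorem \ref{T:obstruction} is a form of the unconditional tree property of Johnson and Zheng \cite{JZ}, and its proof uses the stabilizer technique familiar from \cite{DH}. The new points are the link between commutativity of the classifying group and unconditionality, and the Borel dependence on $p$. The latter has to be obtained although the target relation need not be Borel.

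\subsection{Structure of the paper}
In Section \ref{S:spaces} we build a Banach space from each tree and derive Theorem \ref{T:main} from Theorem \ref{T:obstruction}. Section \ref{S:obstruction}, which is independent of Section \ref{S:spaces}, proves Theorem \ref{T:obstruction}. Section \ref{S:applications} contains the proofs of the corollaries and two further applications. Section \ref{S:final} records what is left open.

\section{Trees, Banach spaces, and sign relations}\label{S:spaces}

In this section we assume Theorem \ref{T:obstruction} and prove Theorem \ref{T:main}. We use three uniformization theorems. A Borel set has a Borel uniformization if its sections are compact and nonempty \cite[28.8]{Kechris}, if they are nonmeager \cite[18.6]{Kechris}, or if they have positive measure for a Borel assignment of probability measures \cite[18.7]{Kechris}.

We identify subsets of $\N$ with points of $2^\N$. A {\bf tree of sets} is a family $T$ of finite subsets of $\N$ which contains $\emptyset$ and is closed under initial segments. The set
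\[\overline{T}:=\{A\subseteq\N\mid A\cap[0,n)\in T\text{ for all } n\}\]
is compact, and its infinite members are the {\bf branches} of $T$. Every $A\subseteq\N$ cuts $\N$ into the intervals
\[I_j(A):=\{n\in\N\mid |A\cap[0,n]|=j\},\qquad j\in\N.\]

Fix $T$. Let $\F_0$ consist of the sets with at most one element. Put $F\in\F_{k+1}$ if there is $A\in\overline{T}$ with $F\cap I_j(A)\in\F_k$ for all $j$, and call such an $A$ a {\bf witness} for $F$. By induction, each $\F_k$ is closed under subsets, and $\F_k\subseteq\F_{k+1}$ by the witness $\emptyset$. The maps $(F,A)\mapsto F\cap I_j(A)$ are continuous. So, again by induction, each $\F_k$ is compact, and so is the set of witnesses for any given $F$.

For a non-negative $a\in c_{00}$ let
\[|a|_k:=\max_{F\in\F_k}\sum_{n\in F}a_n,\qquad\qquad |a|_T:=\sum_{k\geq0}2^{-k-1}|a|_k.\]
Then $\|a\|_\infty\leq|a|_T\leq\|a\|_1$, and $|a|_T$ is monotone in $a$. A {\bf weight} is a vector $a\in c_{00}$ whose support is a chain, along which $a$ is positive and non-increasing. For $w\in c_{00}$ we define
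\[\|w\|_T:=\sup\Big\{\frac{|\langle a,w\rangle|}{|a|_T}\;\Big|\; a\text{ is a weight}\Big\}.\]

Unit vectors are weights, and the restriction of a weight to an interval is a weight or zero. Hence $\|\cdot\|_T$ is a bimonotone norm. We denote its completion by $V_T$. If $w$ is supported on $[0,n)$, then only weights supported on $[0,n)$ matter, and witnesses may be truncated at $n$. So $\|w\|_T$ depends only on which subsets of $[0,n)$ belong to $T$.

The first lemma says that a branch turns $V_T$ into a $c_0$-sum.

\begin{lemma}\label{L:czero}
Let $A$ be a branch of $T$ and let $I_j=I_j(A)$. Then $x\in V_T$ if and only if $\|x|_{I_j}\|_T\to0$.
\end{lemma}

\begin{proof}
Let $a$ be a weight. If $F_j\subseteq I_j$ and $F_j\in\F_k$ for all $j$, then $\bigcup_jF_j\in\F_{k+1}$. Hence $\sum_j\big|a|_{I_j}\big|_k\leq|a|_{k+1}$, and summing over $k$ gives $\sum_j\big|a|_{I_j}\big|_T\leq2|a|_T$. For $w\in c_{00}$ we get
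\[|\langle a,w\rangle|\leq\sum_j\big|a|_{I_j}\big|_T\,\|w|_{I_j}\|_T\leq2|a|_T\max_j\|w|_{I_j}\|_T.\]
Therefore $\max_j\|w|_{I_j}\|_T\leq\|w\|_T\leq2\max_j\|w|_{I_j}\|_T$. Apply this to $w=x|_{[m,n)}$.
\end{proof}

Conversely, an unconditional chain determines a branch. The minimax step below is a version of Pt\'ak's lemma on convex means \cite{Ptak}.

\begin{lemma}\label{L:branch}
There is a Borel map which assigns a branch of $T$ to every pair $(T,M)$, where $T$ is a tree of sets and $M$ is an infinite chain that is unconditional for $\|\cdot\|_T$.
\end{lemma}

\begin{proof}
Write $M=\{n_0<n_1<\cdots\}$ and $M_m=\{n_0,\dots,n_{m-1}\}$. Let $C$ be the least positive integer witnessing unconditionality, and let $e_n$ denote the unit vectors.

The intersection of two chains, if nonempty, consists of consecutive elements of both. So pairing a weight $a$ with $\sum_{i<m}(-1)^ie_{n_i}$ gives an alternating sum with non-increasing terms. Its absolute value is at most $\|a\|_\infty\leq|a|_T$. Thus $\|\sum_{i<m}(-1)^ie_{n_i}\|_T\leq1$, and so $\|\sum_{i<m}e_{n_i}\|_T\leq C$. It follows that $\|a\|_1\leq C|a|_T$ for every weight $a$ supported on $M$.

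Let $k$ be least with $2^{-k}\leq1/C$. Since $|a|_T\leq|a|_k+2^{-k-1}\|a\|_1$, we obtain
\begin{equation}\label{eq:mass}
|a|_k\geq\frac{\|a\|_1}{2C}\qquad\text{for every weight } a \text{ supported on } M.
\end{equation}

\begin{claim}
There is a Borel probability measure $\mu$ on $\F_k$ with $\int g_m\,d\mu\geq1/(2C)$ for all $m\geq1$, where $g_m(F):=|F\cap M_m|/m$.
\end{claim}

\begin{proof}[Proof of Claim.]
Any convex combination of $g_1,\dots,g_r$ has the form $F\mapsto\sum_{n\in F}a_n$, where $a$ is a weight supported on $M$ and $\|a\|_1=1$. By \eqref{eq:mass}, its maximum on $\F_k$ is at least $1/(2C)$. These functions depend only on $F\cap M_r$. So the finite minimax theorem gives a measure which works for all $m\leq r$. The $g_m$ are continuous and $\F_k$ is compact, so any weak limit point of these measures works for all $m$.
\end{proof}

The measures in the claim form a nonempty compact set, so we can choose $\mu$ as a Borel function of $(T,M)$. For finite $F$ we have $g_m(F)\to0$. By bounded convergence, the infinite members of $\F_k$ have positive $\mu$-measure. Hence we can choose an infinite $F\in\F_k$ in a Borel way.

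Since $F$ is infinite, $k>0$. Choose a witness $A$ for $F$, again using compact sections. If $A$ is infinite, then it is a branch and we are done. Otherwise the intersection of $F$ with the last nonempty interval $I_j(A)$ is an infinite member of $\F_{k-1}$, and we repeat with this set. As $\F_0$ has no infinite member, we reach a branch in at most $k$ steps.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{T:main}]
Code each $t\in\N^r$ by the set $\{t_0+\dots+t_i+i\mid i<r\}$, and code infinite sequences in the same way. For $p\in\N^\N$, let $T_p$ consist of $\emptyset$ and the codes of all $t$ with $(p\restriction|t|,t)\in S$. The branches of $T_p$ are the codes of the $y$ with $(p,y)\in[S]$. Write $\|\cdot\|_p$ and $V_p$ for the norm and the space of $T_p$. For each $w\in c_{00}$, the number $\|w\|_p$ is a locally constant function of $(S,p)$.

Let $(v_i)$ enumerate the nonzero rational vectors in $c_{00}$, and let
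\[q_p\colon\ell_1\to V_p,\qquad q_p(y):=\sum_iy_i\frac{v_i}{\|v_i\|_p}.\]
This operator maps the unit vectors onto a dense subset of the sphere of $V_p$, so it is surjective. The coordinates of $v_i/\|v_i\|_p$ are bounded by $1$ and locally constant in $p$. Hence $(p,y)\mapsto q_p(y)$ is continuous into $\R^\N$. Therefore
\[(s,y)\cdot(p,\sigma,x):=(p,\;s\sigma,\;s_\infty x+q_p(y))\]
is a continuous action of $G$ on $\N^\N\times X$. Its orbit equivalence relation is $E_S=\bigsqcup_pE^\pm_{V_p}$, which is Borel uniformly in $S$. Orbits are closed under finite changes of $\sigma$ and $x$, so their closures are the sets $\{p\}\times X$.

The implication (2)$\Rightarrow$(1) is immediate. For (1)$\Rightarrow$(3), apply Theorem \ref{T:obstruction} with $P=B$, and then Lemma \ref{L:branch}.

For (3)$\Rightarrow$(2), let $A_p$ be a branch of $T_p$ which depends on $p\in B$ in a Borel way, and let $I_j=I_j(A_p)$. Each $I_j$ is finite. By compactness of the unit sphere of $\R^{I_j}$, there is a finite set $D_j$ of rational weights supported on $I_j$ with
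\[\tfrac12\|w\|_p\leq\max_{a\in D_j}\frac{|\langle a,w\rangle|}{|a|_{T_p}}\leq\|w\|_p\qquad\text{for all } w \text{ supported on } I_j\]
(if $I_j$ is empty, take $D_j=\emptyset$). We take the first such set in a fixed enumeration, so that $D_j$ is Borel in $p$. Let $f(p,\sigma,x)\in\R^\N$ interleave three sequences:
\begin{itemize}
\item a sequence which lists each entry of $p$ infinitely often, in a fixed pattern;
\item the sequence $(\sigma_j\sigma_{j+1})_j$;
\item the numbers $\sigma_j\langle a,x\rangle/|a|_{T_p}$, for $j\in\N$ and $a\in D_j$, in order of increasing $j$.
\end{itemize}
The map $f$ is Borel. The first two parts of $f(p,\sigma,x)-f(p',\sigma',x')$ tend to zero exactly when $p=p'$ and there is $\varepsilon\in\{\pm1\}$ with $\sigma'_j=\varepsilon\sigma_j$ for all large $j$. In that case, the third part tends to zero exactly when $\|(x'-\varepsilon x)|_{I_j}\|_p\to0$. By Lemma \ref{L:czero}, this means that $x'-\varepsilon x\in V_p$. So $f$ is a reduction to $E_{c_0}$.
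\end{proof}

\section{Abelian classification induces unconditional chains}\label{S:obstruction}

In this section we prove Theorem \ref{T:obstruction}. Fix an abelian Polish group $H$, a Polish $H$-space $Y$, and a Borel reduction $f\colon P\times X\to Y$ from $\bigsqcup_pE^\pm_{V_p}$ to $E^H_Y$. Write $f_p=f(p,\cdot)$.

Fix a compatible invariant metric on $H$. It is automatically complete. Let $|h|$ be the distance from $h$ to the identity, and for $y,y'\in Y$ let
\[d(y,y'):=\inf\{|h|\mid hy=y'\},\]
with $\inf\emptyset=\infty$. Then $d$ is an extended pseudometric, $H$ acts by $d$-isometries, and the sets $\{d<\eta\}$ are analytic. If $H_0$ is a countable dense subset of $H$, then $H_0y$ is $d$-dense in $Hy$.

The idea is that reversing all signs after a suitable place almost preserves $d$-distances between images. This can be repeated at infinitely many places with summable errors. The reversals exist because of statements of the form $d<\eta$, which are only analytic in $p$, and so we cannot expect to select them in a Borel way. We will instead keep track only of lower bounds on $d$, which are coanalytic.

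Give $\Sigma:=\{\pm1\}\times\Q$ the discrete topology, and view the Polish space $Z:=\Sigma^\N$ as a subset of $X$. Baire category always refers to $Z$ unless stated otherwise. Concatenation of strings is written as juxtaposition, and $[t]$ is the basic open set given by $t\in\Sigma^{<\N}$. Negation acts on both components of an element of $\Sigma$. For a rational sequence $w$, we obtain $z+w$ by adding $w$ to the second components of $z$. Let $\tau_l$ be the map which negates all entries with index $\geq l$, both on $Z$ and on $c_{00}$. Then $\tau_l(z+w)=\tau_lz+\tau_lw$. If $w$ is finitely supported, then $z$, $z+w$ and $\tau_lz$ are $E^\pm_{V_p}$-equivalent for every $p$. Finally, set
\[\delta_p(z,z'):=d(f_p(z),f_p(z')),\qquad\qquad Q_i:=2^{-i}\Z\cap[-1,1].\]

\begin{definition}
A {\bf condition} is a triple $c=(t,N,\eta)$, where $t\in\Sigma^m$ for some $m$, $N=\{n_0<\dots<n_{k-1}\}$ is a possibly empty subset of $[0,m)$, and $\eta>0$ is rational. The {\bf stems} of $c$ are the finitely many strings $t+u$, where $u$ is supported on $N$ and $u_{n_i}\in Q_i$ for $i<k$. Let $[c]$ be the union of the sets $[s]$ over all stems $s$, and let $\eta_c:=(1+2^{-k})\eta$. For rational $w\in c_{00}$ put
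\begin{align*}
\|w\|_{p,c}&:=\max\{\|\theta w\|_p\mid\theta\in\{\pm1\}^\N\text{ is constant on }[m,\infty)\},\\
R_p(c,w)&:=\{z\in[c]\mid z+w\in[c]\text{ and }\delta_p(z,z+w)<\eta_c\}.
\end{align*}
We say that $c$ is {\bf $p$-separating} if $R_p(c,w)$ is meager whenever $\|w\|_{p,c}>1$.
\end{definition}

Notice that $R_p(c,w)$ is empty unless $w$ vanishes on $[0,m)\setminus N$. There are only countably many conditions. The set of $p$ for which a given section of an analytic set is nonmeager is analytic \cite[29.22]{Kechris}. Hence, for each $c$, the set of $p$ such that $c$ is $p$-separating is coanalytic.

In the next two lemmas $p$ is fixed, and we omit it from the notation. The first lemma is the only place where we use that $f$ preserves inequivalence.

\begin{lemma}\label{L:start}
There is a separating condition of the form $(t,\emptyset,\eta)$.
\end{lemma}

\begin{proof}
Suppose not. For $m\in\N$ and rational $\eta>0$, consider the set of $z$ for which some rational $w\in c_{00}$ vanishes below $m$ and satisfies $\|w\|>1$ and $\delta(z,z+w)<\eta$. This set is analytic. By our assumption it is nonmeager in every $[t]$ with $|t|\geq m$, so it is comeager.

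Let $C=\bigcap_jO_j$ be a dense $G_\delta$ set, with each $O_j$ open, which is contained in all of these sets. We may assume that $f$ is continuous on $C$, and that $C$ is invariant under adding rational vectors from $c_{00}$.

Pick $z_0\in C$. Given $z_j\in C$, choose $m_j$ larger than all earlier $m_i$ and beyond the supports of all earlier $w_i$, so that $[z_j\restriction m_j]\subseteq O_j$. Choose a rational $w_j\in c_{00}$ which vanishes below $m_j$, with $\|w_j\|>1$ and $\delta(z_j,z_j+w_j)<2^{-j}$. Let $z_{j+1}=z_j+w_j$.

The $z_j$ converge to $z_\infty=z_0+\sum_jw_j$, and $z_\infty\in C$. We have $f(z_{j+1})=h_jf(z_j)$ with $|h_j|<2^{-j}$. The products $h_j\cdots h_0$ converge to some $h\in H$, and by continuity $f(z_\infty)=hf(z_0)$. So $z_\infty$ and $z_0$ are equivalent. They have the same sign components, and therefore $\sum_jw_j\in V$. This is impossible, since the $w_j$ are supported on successive intervals and $\|w_j\|>1$.
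\end{proof}

The second lemma is where we use that $H$ is abelian.

\begin{lemma}\label{L:extend}
Let $c=(t,N,\eta)$ be separating and let $m=|t|$.
\begin{enumerate}
\item For every $t'$ extending $t$, the condition $(t',N,\eta)$ is separating.
\item For some $t'$ properly extending $t$, the condition $(t',N\cup\{m\},\eta)$ is separating.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $c'=(t',N,\eta)$. Then $R(c',w)\subseteq R(c,w)$. If $R(c',w)$ is nonempty, then $w$ vanishes on $[m,|t'|)$, and so $\|w\|_{c'}=\|w\|_c$.

For (2), let $t_1$ be $t$ followed by the entry $(1,0)$. Let $L$ be the set of stems of $(t_1,N\cup\{m\},\eta)$, and note that $t_1\in L$. Put $\kappa:=2^{-|N|-1}\eta/6$, and write $y\approx y'$ for $d(y,y')<\kappa$. Below, $\zeta$ ranges over $Z$.

Let $s\in L$. For any string $r$, the points $t_1r\zeta$ and $sr\zeta$ are equivalent. So the analytic sets $\{\zeta\mid hf(t_1r\zeta)\approx f(sr\zeta)\}$, for $h\in H_0$, cover $Z$. One of them is comeager in a basic open set. Treating the elements of $L$ in turn and lengthening $r$ each time, we find one string $r$ and elements $h_s\in H$ with
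\begin{equation}\label{eq:stem}
h_sf(t_1r\zeta)\approx f(sr\zeta)\qquad\text{for all } s\in L\text{ and comeager many }\zeta.
\end{equation}
Let $l=|t_1r|$. The same argument, applied to the map $\tau_l$, gives a string $r'$ and $h\in H$ with
\begin{equation}\label{eq:flip}
hf(t_1rr'\zeta)\approx f\big(t_1r(-r')(-\zeta)\big)\qquad\text{for comeager many }\zeta.
\end{equation}
Let $t'=t_1rr'$, $m'=|t'|$ and $c'=(t',N\cup\{m\},\eta)$. The stems of $c'$ are the strings $srr'$ with $s\in L$, and $\eta_{c'}=\eta_c-6\kappa$.

\begin{claim}\label{Cl:flip}
For comeager many $z\in[c']$ we have $d(f(\tau_lz),hf(z))<3\kappa$.
\end{claim}

\begin{proof}[Proof of Claim.]
Let $s\in L$ and $z=srr'\zeta$. Using \eqref{eq:stem}, then \eqref{eq:flip}, then commutativity, and then \eqref{eq:stem} again, we get for comeager many $\zeta$ that
\[f(\tau_lz)\approx h_sf\big(t_1r(-r')(-\zeta)\big)\approx h_shf(t_1rr'\zeta)=hh_sf(t_1rr'\zeta)\approx hf(z).\qedhere\]
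\end{proof}

Suppose now that $\|w\|_{c'}>1$, as witnessed by $\theta$. We may assume that $R(c',w)$ is nonempty, so that $w$ vanishes on the interval $(m,m')$. Recall that $m<l\leq m'$.

If $\theta_m=\theta_{m'}$, then $\|w\|_c>1$. So $R(c',w)\subseteq R(c,w)$ is meager.

If $\theta_m=-\theta_{m'}$, then $\|\tau_lw\|_c>1$, and so $R(c,\tau_lw)$ is meager. Let $z\in R(c',w)$ be such that both $z$ and $z+w$ satisfy Claim \ref{Cl:flip}. This excludes only a meager set of $z$. Since $h$ is an isometry,
\[\delta(\tau_lz,\tau_lz+\tau_lw)<\delta(z,z+w)+6\kappa<\eta_c.\]
Also $\tau_l$ preserves $[c]$, because $l>m$. Hence $\tau_lz\in R(c,\tau_lw)$. As $\tau_l$ is a homeomorphism, $R(c',w)$ is meager in this case too.
\end{proof}

We now iterate Lemma \ref{L:extend}, inserting generic strings between the steps.

\begin{proof}[Proof of Theorem \ref{T:obstruction}]
Let $\Xi:=(\Sigma^{<\N})^\N$, with $\Sigma^{<\N}$ discrete. For $p\in P$ and $\xi\in\Xi$ we define $p$-separating conditions $c_k=(t_k,N_k,\eta)$ with $|N_k|=k$. The condition $c_k$ will depend only on $p$ and $\xi\restriction k$.

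Let $c_0$ be given by Lemma \ref{L:start}. Given $c_k$, first extend $t_k$ by $\xi_k$. If $k>0$, append as few copies of $(1,0)$ as are needed for the length $m$ of the string to satisfy $\pi(m)=\max N_k$. If $k=0$, let $m=|t_0\xi_0|$. By Lemma \ref{L:extend}(1) the resulting condition is $p$-separating. Let $c_{k+1}$, with $N_{k+1}=N_k\cup\{m\}$, be given by Lemma \ref{L:extend}(2).

At each step we choose from a nonempty subset of a countable set, and by induction this subset is coanalytic uniformly in $p$. A coanalytic subset of $P\times\N$ with nonempty sections has a Borel uniformization \cite[35.1]{Kechris}. So we can make the choices in such a way that each $c_k$ is a Borel function of $(p,\xi)$. Then
\[M(p,\xi):=\bigcup_kN_k\]
is an infinite chain which depends on $(p,\xi)$ in a Borel way.

\begin{claim}\label{Cl:generic}
For each $p$ and comeager many $\xi\in\Xi$, the chain $M(p,\xi)$ is unconditional for $\|\cdot\|_p$.
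\end{claim}

\begin{proof}[Proof of Claim.]
Fix $p$ and omit it from the notation. Let $R$ be the union of the sets $R(c,w)$, over all separating $c$ and all rational $w\in c_{00}$ with $\|w\|_c>1$. Then $R$ is covered by closed nowhere dense sets $K_0,K_1,\dots$.

Given $j$ and $\xi\restriction k$, the condition $c_k$ has finitely many stems. So we can choose $\xi_k$ with $[s\xi_k]\cap K_j=\emptyset$ for every stem $s$, and then $[c_{k+1}]\cap K_j=\emptyset$. It follows that, for comeager many $\xi$,
\begin{equation}\label{eq:avoid}
R\cap\bigcap_k[c_k]=\emptyset.
\end{equation}
Fix such a $\xi$. Let $M=\{n_0<n_1<\cdots\}$ be its chain, and let $z^*=\bigcup_kt_k$. Call a sequence $u$ a {\bf grid vector} if it is supported on $M$ and $u_{n_i}\in Q_i$ for all $i$. Then $z^*+u\in\bigcap_k[c_k]$ for every grid vector $u$.

Suppose that $M$ is not unconditional. By bimonotonicity, no tail $\{n_i\mid i\geq i_0\}$ is unconditional either. So every tail supports some $w\in c_{00}$ of arbitrarily small norm with $\max_\theta\|\theta w\|>2$. The entries of $w$ are bounded by $\|w\|$, and rounding them towards zero to obtain a grid vector changes $w$ by at most $2^{-i_0+1}$ in $\ell_1$-norm. Hence there are grid vectors $w_0,w_1,\dots\in c_{00}$, supported on successive intervals, with
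\[\|w_j\|<2^{-j}\qquad\text{and}\qquad\max_\theta\|\theta w_j\|>1.\]

For $J\subseteq\N$ let $z_J=z^*+\sum_{j\in J}w_j$. The sum is a grid vector, so $z_J\in\bigcap_k[c_k]$. It also lies in $V$, so $z_J$ is equivalent to $z^*$. Let $j\notin J$, and take $k$ so large that $N_k$ contains the support of $w_j$. Then $\|w_j\|_{c_k}>1$, and \eqref{eq:avoid} gives
\begin{equation}\label{eq:far}
\delta(z_J,z_{J\cup\{j\}})\geq\eta_{c_k}>\eta.
\end{equation}

On the other hand, the analytic sets $\{J\mid d(f(z_J),hf(z^*))<\eta/2\}$, for $h\in H_0$, cover $2^\N$. One of them is comeager in a basic open subset of $2^\N$. It then contains both $J$ and $J\cup\{j\}$, for some $J$ and some $j\notin J$. This contradicts \eqref{eq:far}.
\end{proof}

The set of pairs $(p,\xi)$ for which $M(p,\xi)$ is unconditional for $\|\cdot\|_p$ is Borel, and by Claim \ref{Cl:generic} its sections are comeager. By \cite[18.6]{Kechris} it has a Borel uniformization $p\mapsto\xi(p)$. The map $p\mapsto M(p,\xi(p))$ is as required.
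\end{proof}

\section{Applications}\label{S:applications}

\subsection{The complexity of abelian classifiability}
Call a tree $S$ on $\N\times\N$ {\bf uniformizable} if there is a Borel map $u\colon\N^\N\to\N^\N$ with $(p,u(p))\in[S]$ for all $p$. The set of uniformizable trees is $\BSigma^1_2$-complete \cite[Section 5]{AK}.

\begin{proof}[Proof of Corollary \ref{C:complexity}]
The first assertion is Theorem \ref{T:main} with $B=\N^\N$. Since $E_S$ is Borel uniformly in $S$, a Borel code for $E_S$ can be computed continuously from $S$.

Let $\mathcal{K}$ be a class as in (2). By Theorem \ref{T:main}, $E_S\in\mathcal{K}$ if and only if $S$ is uniformizable. This proves (2), and the hardness part of (1). The relation $E\leq_BF$ between Borel equivalence relations is $\BSigma^1_2$ in the codes, which completes (1).

If $\mathcal{B}$ were as in (3), then $S$ would fail to be uniformizable exactly when $F\leq_BE_S$ for some $F\in\mathcal{B}$. This is a $\BSigma^1_2$ condition on $S$. So a $\BSigma^1_2$-complete set would be $\BPi^1_2$, which is impossible.
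\end{proof}

\subsection{A failure that category and measure do not detect}

\begin{proof}[Proof of Corollary \ref{C:invisible}]
There is a tree $S$ which is not uniformizable although every section of $[S]$ is nonempty \cite[18.17]{Kechris}. Let $W$ be the corresponding Polish $G$-space. By Theorem \ref{T:main}, $E^G_W$ is not classifiable by abelian group actions. Applying the same theorem with $B=\{p\}$ gives (1).

By the Jankov--von Neumann theorem, $[S]$ has a uniformizing function $u$ which is measurable for the $\sigma$-algebra generated by the analytic sets. Given a Borel probability measure on $W$, the function $u$ is Borel on a Borel set $B$ which is conull for the projected measure. Then $B\times X$ is as required in (3).

For (2), let $g_0\colon Y\to\N^\N$ be the first coordinate of $g$. It is continuous on a dense $G_\delta$ set, on which $u\circ g_0$ is Baire-measurable. So both $g_0$ and $u\circ g_0$ are continuous on some dense $G_\delta$ set $C\subseteq Y$. The restriction of $u$ to $g_0[C]$ has analytic graph, and therefore extends to a Borel function $u'$ on $\N^\N$. The Borel set $B=\{p\mid(p,u'(p))\in[S]\}$ contains $g_0[C]$. By Theorem \ref{T:main}, we may take $W'=B\times X$.
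\end{proof}

\subsection{Cohomology with Polish coefficients}
Let $K$ be a countable CW-complex and let $A$ be an abelian Polish group. The cellular cochains of $K$ with coefficients in $A$ form abelian Polish groups, and the coboundary maps are continuous. Say that $E$ is {\bf classifiable by cohomology with Polish coefficients} if, for some $K$, $A$ and $n$, it is Borel reducible to the relation of being cohomologous on $n$-cocycles.

\begin{proposition}\label{P:cohomology}
Conditions (1)--(3) of Theorem \ref{T:main} are also equivalent to the restriction of $E_S$ to $B\times X$ being classifiable by cohomology with Polish coefficients.
\end{proposition}

\begin{proof}
Being cohomologous is an orbit equivalence relation of an abelian Polish group. So it suffices to classify $E_{c_0}$ by cohomology. The relation $E_{c_0}$ is Borel bireducible with equality of subsets of $\N$ modulo the ideal $\mathcal{Z}$ of sets of density zero \cite[Chapter 6]{Kanovei}. Under symmetric difference, $\mathcal{Z}$ is a Polishable subgroup of $2^\N$. Let
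\[A:=\{a\in(\Z/4\Z)^\N\mid\{n\mid a_n\text{ is odd}\}\in\mathcal{Z}\}.\]
We give $A$ the Polish topology that it has as a closed subgroup of $(\Z/4\Z)^\N\times\mathcal{Z}$. Then $2A=\{2\cdot1_J\mid J\in\mathcal{Z}\}$. So $J\mapsto2\cdot1_J$ reduces equality modulo $\mathcal{Z}$ to equality in $A/2A=\mathrm{H}^2(\R\mathrm{P}^2;A)$.
\end{proof}

Thus this form of cohomological classification is also $\BSigma^1_2$-hard, and it too has no complete obstruction in the sense of Corollary \ref{C:invisible}.

\subsection{Convergent series up to sign}
Theorem \ref{T:obstruction} has content even for a single norm. Let $V$ be the space of convergent series, with $\|w\|=\max_I|\sum_{n\in I}w_n|$, where $I$ ranges over intervals. This norm is bimonotone. A sum of $m$ distinct unit vectors has norm $m$, while their alternating sum has norm $1$, so no infinite set is unconditional. Hence $E^\pm_V$ is not classifiable by abelian group actions, although it is induced by the TSI group $\Delta\ltimes V$. This gives, incidentally, a concrete example separating TSI classification from abelian classification, a question raised in \cite{Allison}.

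\section{The space below $c_0$}\label{S:final}

Corollary \ref{C:complexity} covers every notion of classification that lies between $E_{c_0}$ and the abelian group actions. It leaves two things open.

First, it gives completeness when the target is a fixed Borel equivalence relation, but only hardness for abelian classifiability of arbitrary Borel relations. Orbit equivalence relations of abelian groups need not be Borel, and we have not proved a matching upper bound in that generality.

Second, it says nothing about targets to which $E_{c_0}$ does not reduce. These include the coset relations of the spaces $\ell_p$. They also include cohomology with countable coefficients, whose cochain groups are non-Archimedean. Our examples cannot reach the latter, since each of them contains the turbulent coset relation of a Banach space. It would be interesting to know whether Borel reducibility to the coset relation of $\ell_1$, or to $E_0^\N$, is $\BSigma^1_2$-complete.

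\end{document}
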